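# Finite time blowup for the three-dimensional defocusing energy-supercritical wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the real-valued defocusing wave equation $\partial_t^2u-\Delta u+u^p=0$ on $\mathbb R^3$. We prove that, for every sufficiently large odd $p$, there are smooth, radial, compactly supported data whose solution blows up in finite time. Blowup for this equation was previously known only in dimensions $d\ge4$. The mechanism is a cascade of reflections at the levels $u=\pm1$. The proof is not computer-assisted.

**Contents.** 1. Introduction. 2. Proof of the Main Theorem. 3. Estimates for Large Powers. 4. Existence of a Self-Reproducing Profile. 5. Existence of a Fixed Point. Appendix A. Miscellaneous Lemmas.

## 1. Introduction

We study the real-valued defocusing nonlinear wave equation (NLW)
$$
\begin{cases}\partial_t^2u-\Delta u+u^p=0,\quad x\in\mathbb R^d,\\ (u,\partial_tu)|_{t=0}=(u_0,u_1),\end{cases}\tag{1.1}
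$$
where $p$ is odd. The symmetry $u\mapsto\lambda^{2/(p-1)}u(\lambda t,\lambda x)$ leaves the $\dot H^{s_c}\times\dot H^{s_c-1}$ norm unchanged, where
$$
s_c=\frac d2-\frac2{p-1}.
$$
The equation is energy-supercritical when $s_c>1$. For $d=3$ this means $p>5$.

In three dimensions, smooth solutions are global for $p<5$ by Jörgens [10], and for $p=5$ by Struwe [19] and Grillakis [9]. For $p>5$, a solution that stays bounded in the critical space is global [11, 12], but the unconditional question has remained open. It is the three-dimensional wave case of Bourgain's problem [4] on global existence for the defocusing supercritical wave and Schrödinger equations. We answer it in the negative for large $p$.

**Theorem 1.1.** *There is $p_0$ such that the following holds for every odd $p\ge p_0$. There exist real radial $u_0,u_1\in C_c^\infty(\mathbb R^3)$ for which the smooth solution of (1.1) has a finite forward lifespan $T_*$, and*
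$$
\limsup_{t\uparrow T_*}\|u(t)\|_{L^\infty(\mathbb R^3)}=\infty .
$$

By scaling, the data can be taken arbitrarily small in $H^s\times H^{s-1}$ for any $1\le s<s_c$. By finite speed of propagation, blowup follows on $\mathbb R^d$ and $\mathbb T^d$ for all $d\ge3$, with the same $p_0$. The proof uses compactness and contradiction. It gives no value of $p_0$, and it does not determine the rate or the stability of the blowup.

For the defocusing Schrödinger equation, the first blowup solutions were constructed by Merle, Raphaël, Rodnianski and Szeftel [13]. Chen, Shen and Zhang [8] then proved unconditional uniqueness at the critical regularity in the cubic and quintic cases. Thus, wherever such a singularity exists, it cannot be avoided by passing to another $C_t\dot H^{s_c}$ solution. The question of where defocusing singularities do exist was the starting point of this work. For the Schrödinger equation they have since been found in dimensions three to five [5], and a stable example is given in [14].

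For the wave equation, Tao [21] obtained blowup for a three-dimensional system with a specially designed potential. The complex-valued pure power equation was treated for $d\ge4$ by Shao, Wei and Zhang [17] and by Buckmaster and Chen [6]. For real solutions, Cadiot, Ionescu and Palasek [7] gave computer-assisted constructions in dimensions $d\ge6$, and Shao, Wei and Zhang [18] proved blowup for all $d\ge4$ and large odd $p$. As explained in [18], the radial Euler profiles behind that result do not exist when $d=3$. Smooth self-similar profiles do not exist there either [21].

Like [7, 21], we work with discrete self-similarity. The limit $p\to\infty$ was studied in one dimension by Tao [20], who identified it as an elastic obstacle problem and observed that the reflections are governed by Liouville's equation. Lemma 3.2 below is a radial form of that observation. Elastic obstacle problems go back to Schatzman [16] and Bamberger and Schatzman [1]. The folding in Section 3.3 iterates Pitman's transform [15] at two walls; compare [2, 3]. We prove all the facts of this kind that we use. The new point is that, in the radial problem, an interrupted reflection leaves behind a thin layer which can both amplify the wave and reproduce itself.

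## 2. Proof of the Main Theorem

### 2.1. Outline of the Proof

For a radial solution on $\mathbb R^3$, put
$$
\xi=t+r,\quad\eta=t-r,\quad s=\xi-\eta,\quad U=su,\quad A=U_\xi,\quad N=\tfrac14su^p .
$$
Then (1.1) becomes
$$
A_\eta=-N,\qquad u(\xi,\eta)=\frac1s\int_\eta^\xi A(\xi',\eta)\,d\xi'. \tag{2.1}
$$
We work on triangles $\mathcal T_T=\{-T\le\eta\le\xi\le0\}$. We call $\eta$ the time and the lines $\xi=\text{const}$ the rays.

**Part 1: The Estimate Part.** For large $p$, the levels $u=\pm1$ act as walls. A reflection replaces $A$ by $\pm2-A$ on a ray, and so lowers a large value of $|A|$ by $2$. In Section 3 we solve the limit problem explicitly. We also show that, on the finer scale $s/p$, each reflection is described by a logistic equation.

**Part 2: The Profile Part.** Suppose a reflection stops near the ray $\xi=0$ and resumes at a slightly smaller radius. Since the scale $s/p$ has changed in between, a thin layer is left behind. Further reflections make this layer oscillate. We arrange that its value at $\xi=0$ restores exactly the loss from the $b$ reflections of one period. After $n$ periods the radius has shrunk to the width of the layer. The layer then dictates the reflection times, including the interruption that creates a new layer. Section 4 solves the resulting finite system of equations.

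**Part 3: The Fixed Point Part.** In Section 5 we superpose $n$ layers and correct them to an exact fixed point of the return map.

### 2.2. The Return Map

Let $(G_p)$ be the statement that all real radial $C_c^\infty(\mathbb R^3)$ data give forward global smooth solutions. Under $(G_p)$, every $A_0\in C^\infty[-T,0]$ determines a smooth solution of (2.1) on $\mathcal T_T$ with $A(\cdot,-T)=A_0$ (Lemma A.1). For $\Lambda>1$ and an integer $b$, define
$$
\Phi_\Lambda(A_0)(\xi)=(-1)^b\Lambda^{-\frac2{p-1}}A(\xi/\Lambda,-T/\Lambda). \tag{2.2}
$$

The layers are built from the equation
$$
\rho m'=m(X-m),\qquad\zeta\le0, \tag{2.3}
$$
where $\rho>0$, $X$ is bounded and $\inf X>0$. Its *full solution* is given by
$$
\frac1{m(\zeta)}=\int_0^\infty\exp\Big(-\frac1\rho\int_{\zeta-\rho t}^\zeta X\Big)dt .
$$
For $0<\mu<\inf X$, its *partial solution* with $m(0)=\mu$ is
$$
m=\frac{\mu e^{Y/\rho}}{1-\frac\mu\rho\int_\zeta^0e^{Y/\rho}},\qquad Y(\zeta)=\int_0^\zeta X .
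$$
The partial solution decays exponentially as $\zeta\to-\infty$.

Fix positive integers $J,b,n$ and an odd integer $W_*$, and put $W_\flat=W_*+2(J+1)-2b$. A parameter is a vector
$$
P=(a,\mu_1,\mu_2,\eta_\flat,\eta_{-1},\eta_0,\dots,\eta_{J+1}),\qquad\eta_\flat<\eta_{-1}<\dots<\eta_{J+1}<0 .
$$
Set $\kappa=a+2bn-W_*$ and $\rho_j=\eta_j/\eta_{-1}$, and define
$$
\begin{aligned}
X_{-1}&=1-2m_{-1},\\
X_j&=2m_j-X_{j-1}-2/\kappa\qquad(0\le j\le J),\\
z_P&=\kappa(X_J-2m_{J+1}-1)+2(J+1).
\end{aligned}\tag{2.4}
$$
Here $m_j$ solves (2.3) with $\rho=\rho_j$ and $X=X_{j-1}$, where $X_{-2}=1$. It is the full solution for $0\le j\le J$. The other two are partial, with $m_{-1}(0)=\mu_1$ and $m_{J+1}(0)=\mu_2$. We only consider parameters with $\kappa>0$, $0<\mu_i<\frac12$, and $\inf X_j>\frac12$ for $0\le j\le J$. Put
$$
F_0=z_P(0)-2b,\qquad\alpha_P(\zeta)=a+z_P(\zeta)-F_0e^\zeta .
$$
Thus $\alpha_P(-\infty)=a$ and $\alpha_P(0)=a+2b$.

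For a continuous profile $\alpha$, let $\phi(\eta)$ be its mean over $[\eta,0]$, and set
$$
\begin{gathered}
F_1=\phi(\eta_0)-W_*,\qquad F_2=\phi(\eta_\flat)-W_\flat,\\
F_3=\Big(\phi'(\eta_\flat),\ \phi'(\eta_0),\ \phi(\eta_{-1})-W_*,\ \big(\phi(\eta_j)-W_*-2j\big)_{j=1}^{J+1}\Big).
\end{gathered}
$$
With $\alpha=\alpha_P$, this defines a smooth map $P\mapsto F=(F_0,F_1,F_2,F_3)\in\mathbb R^{J+7}$ of $J+7$ variables.

We now state the main results of Sections 4 and 5.

**Proposition 2.1.** *There are $J,b,W_*$, $n\ge3$, and a parameter $P_*$ such that $F(P_*)=0$, $DF(P_*)$ is invertible, and $\alpha=\alpha_{P_*}$ has the following properties.*

1. *$\phi>W_\flat$ on $(-\infty,0]\setminus\{\eta_\flat\}$, and $\phi''(\eta_\flat)>0$.*
2. *On $[\eta_\flat,0]$, $\phi=W_*$ only at $\eta_{-1}$ and $\eta_0$. Moreover $\phi'(\eta_{-1})>0$ and $\phi''(\eta_0)>0$.*
3. *Every other odd integer in $(W_\flat,a+2b)$ is attained by $\phi$ exactly once on $[\eta_\flat,0]$, at a point where $\phi'>0$.*
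4. *$|a|<1$, $W_\flat<W_*$, $W_\flat+2b<a$, and $\inf\alpha+2b(n-2)>W_\flat$.*

**Proposition 2.2.** *Let $b$ be as in Proposition 2.1. If $p$ is odd and sufficiently large and $(G_p)$ holds, then there are $T>0$, $\Lambda>1$ and a nonzero $A_0\in C^\infty[-T,0]$ with $\Phi_\Lambda(A_0)=A_0$.*

**Proof of Theorem 1.1.** Suppose $(G_p)$ holds for a large odd $p$. Let $u$ be the solution on $\mathcal T_T$ with the datum $A_0$ of Proposition 2.2. By uniqueness,
$$
u(\xi,\eta)=(-1)^b\Lambda^{-\frac2{p-1}}u(\xi/\Lambda,\eta/\Lambda).
$$
Since $u$ is bounded on $\mathcal T_T$, this forces $u=0$, a contradiction. So $(G_p)$ fails. The statement about the $L^\infty$ norm is the standard continuation criterion. ∎

## 3. Estimates for Large Powers

In this section $p\to\infty$ through odd integers. We let $u=u_p$ be smooth solutions of (2.1) on a fixed triangle $\mathcal T_{L'}$, with $|A|\le C$ and $|u|\le1$ at $\eta=-L'$. Statements about the wall $u=1$ apply to the wall $u=-1$ after replacing $u$ by $-u$. We often use
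$$
N_\xi=\tfrac14u^{p-1}\big(pA-(p-1)u\big). \tag{3.1}
$$

### 3.1. Energy and Logistic Estimates

Put $V=sNu/(p+1)\ge0$ and $B=U_\eta$. Direct computation gives
$$
\partial_\eta\frac{A^2}2+V_\xi=-\frac{p-1}{p+1}Nu,\qquad\partial_\xi\frac{B^2}2+V_\eta=\frac{p-1}{p+1}Nu. \tag{3.2}
$$
On the axis $s=0$ we have $V=0$ and $B=-A$. Integrating the first identity and then the second yields
$$
\sup_\eta\int(A^2+V)\,d\xi+\sup_\xi\int B^2\,d\eta+\iint Nu\le C. \tag{3.3}
$$
Hence $U$ is bounded in $C^{1/2}$, and $|U|\le s+o(1)$ uniformly.

Given times $\eta'<\eta''$, write
$$
v=A(\cdot,\eta')-1,\qquad D=A(\cdot,\eta')-A(\cdot,\eta'')=\int_{\eta'}^{\eta''}N\,d\eta .
$$

**Lemma 3.1.** *Suppose $s\ge c$ and $u\ge-1+c$ on a rectangle $I\times[\eta',\eta'']$, and $\eta''-\eta'\le\sigma\le c$. Let $\tau=(\xi-\eta')/p$. For large $p$, we have $D\ge-Ce^{-\sigma p}$ and*
$$
\big|\tau D'-D(v-D/2)\big|\le C(1+|v|+|D|)\big(\sigma|D|+e^{-\sigma p}\big), \tag{3.4}
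$$
*where $C$ depends only on $c$ and on an upper bound for $s$.*

*Proof.* Where $|u|\le1-\sigma$, we have $|N|\le Ce^{-\sigma p}$ and $\tau|N_\xi|\le C(1+|A|)e^{-\sigma p}$. Elsewhere $|u-1|\le\sigma$ and $N>0$, and (3.1) gives
$$
\tau N_\xi=N\big(A-1+O(\sigma(1+|A|))\big).
$$
In particular $\int|N|\,d\eta\le|D|+Ce^{-\sigma p}$, so $|A|\le C+|v|+|D|$. Now integrate in $\eta$ and use $\int N(A-1)\,d\eta=D(v-D/2)$. ∎

If $\sigma$ is small, $K\ge1$ and $|v|\le K$ on $I$, then (3.4) gives $\tau D'\le-D^2/8$ wherever $D\ge4K$. Therefore
$$
D\le4K\quad\text{at distance at least }C/p\text{ from the left end of }I. \tag{3.5}
$$

The next lemma holds up to the axis.

**Lemma 3.2.** *Let $\eta_1\le\xi_1$ and $0<c<\frac14$, and suppose $|A(\cdot,\eta_1)|\le1-4c$ on $[\xi_1,\xi_2]$. For each fixed $\epsilon>0$, we have $A(\xi,\eta)-A(\xi,\eta_1)\to0$ uniformly for $\xi_1+2\epsilon\le\xi\le\xi_2$ and $\eta_1\le\eta\le\xi$.*

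*Proof.* Let $g(\xi)=\int_{\eta_1}^\xi Nu\,d\eta$ and $\Pi(\xi)=\int_{\eta_1}^\xi V\,d\eta$. Then $\Pi\le Cg/p$ and $\int|N|\,d\eta\le g/(1-c)+o(1)$. If $A_1,A_2$ are the values of $A$ at the two ends of a ray, then
$$
\tfrac12(A_1^2-A_2^2)\le A_1(A_1-A_2)\le(1-4c)\int|N|\,d\eta .
$$
So (3.2) gives $\Pi'\le-2cg+o(1)$ on $[\xi_1,\xi_2]$. By (3.3), $\Pi=O(1/p)$ at some point of $[\xi_1,\xi_1+\epsilon]$. Since $\Pi\ge0$, it follows that $g=o(1)$ at some point of $[\xi_1,\xi_1+2\epsilon]$.

As long as $g\le c$, we have $|A|\le1-2c$ along the whole ray. The integrand in
$$
g'=\frac14\int_{\eta_1}^\xi u^p\big((p+1)A-pu\big)\,d\eta
$$
is then nonpositive where $|u|\ge1-c$, and exponentially small elsewhere. Thus $g$ stays $o(1)$. ∎

### 3.2. The Reflection Law

**Lemma 3.3.** *Let $0<h\le1$ with $ph\to\infty$. Suppose $s\ge c$ and $u\ge-1+c$ on $hI\times[\eta',\eta'']$. If $v(h\,\cdot)\rightharpoonup\bar v$ and $D(h\,\cdot)\rightharpoonup\bar D$ in $L^2(I)$, then $\bar D\in\{0,2\bar v_+\}$ almost everywhere.*

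*Proof.* We have $\bar D\ge0$. Along a subsequence, $\omega_p=1+|v(h\,\cdot)|+|D(h\,\cdot)|$ has a weak limit $\omega$.

Assume first that $\eta''-\eta'\le\sigma\le c$, and put
$$
Y_p(\xi)=\frac1{ph}\log\max\big(D(h\xi),e^{-\sigma ph/2}\big).
$$
Where $Y_p>-\sigma/2$, (3.4) gives
$$
(h\xi-\eta')Y_p'=(v-D/2)(h\xi)+O(\sigma\omega_p).
$$
Since $D(h\,\cdot)$ is bounded in $L^2$, a subsequence of $Y_p$ converges uniformly, and weakly in $H^1$, to some $Y\le0$. On $\{Y<0\}$ we have $\bar D=0$. The last identity passes to the limit on the open set $\{Y>-\sigma/2\}$, and $Y'=0$ almost everywhere on $\{Y=0\}$. Hence
$$
|\bar D(\bar v-\bar D/2)|\le C\sigma\omega\bar D. \tag{3.6}
$$

In general, divide $[\eta',\eta'']$ into intervals of length at most $\sigma$. Since $A$ is monotone in $\eta$ up to $o(1)$, (3.6) holds on each of them with the same $\omega$. The expressions $\bar D(\bar v-\bar D/2)=\frac12(\bar v^2-(\bar v-\bar D)^2)$ telescope, so (3.6) holds for the whole interval. Let $\sigma\to0$. ∎

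The *running maximum* of a function $f$ on an interval is $M(\xi)=\max_{\xi'\le\xi}f(\xi')$. If $f$ is absolutely continuous, then $M'=f'\mathbf 1_{\{f=M\}}$ almost everywhere.

**Lemma 3.4.** *Let $f,\Gamma$ be absolutely continuous on a compact interval, with $\Gamma'\in\{0,f'_+\}$ almost everywhere. Suppose every $\xi\in\operatorname{supp}\Gamma'$ satisfies*
$$
f(\xi)=M(\xi),\qquad(f-2\Gamma)(\xi)\ge(f-2\Gamma)(\xi'')\quad\text{for all }\xi''>\xi. \tag{3.7}
$$
*Then $\Gamma'=M'\mathbf 1_{\{\xi>\gamma\}}$ for some $\gamma$.*

*Proof.* We may assume $\Gamma'\ne0$. Let $\gamma=\min\operatorname{supp}\Gamma'$. The first condition gives $\Gamma'\in\{0,M'\}$.

For $\gamma\le\xi_1<\xi_2$, let $\xi$ be the last point of the support with $\xi\le\xi_1$. Choose $\xi''\in[\xi,\xi_2]$ with $f(\xi'')=M(\xi_2)$. Then
$$
2\big(\Gamma(\xi_2)-\Gamma(\xi_1)\big)\ge2\big(\Gamma(\xi'')-\Gamma(\xi)\big)\ge M(\xi_2)-M(\xi_1).
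$$
So $2\Gamma'\ge M'$ to the right of $\gamma$, and hence $\Gamma'=M'$ there. ∎

**Lemma 3.5.** *In Lemma 3.3, assume also that $ph\ge p^c$, and that $u\ge0$ and $|A|\le C$ on the rectangle. Let $f$ be a primitive of $\bar v$ and $M$ its running maximum. Then*
$$
\bar D=2M'\mathbf 1_{\{\xi>\gamma\}}\quad\text{for some }\gamma .
$$
*If $f<M$ on a compact set $I'$, then $N$ and $N_\xi$ are smaller than any power of $1/p$ on $hI'\times[\eta',\eta'']$.*

*Proof.* Put $w(\xi,\eta)=h^{-1}(U-s)(h\xi,\eta)$, so that $u=1+hw/s$. The derivative $w_\xi=A-1$ is bounded and nonincreasing in $\eta$. The bound on $\int V\,d\xi$ in (3.3) gives $w\le o(1)$. Hence $w\le f-M+o(1)$, which proves the last assertion and the first condition in (3.7).

If $\xi\in\operatorname{supp}\bar D$, there are $\xi_p\to\xi$ and times $\eta_p$ with $w(\xi_p,\eta_p)\to0$. For $\xi''>\xi$,
$$
\int_{\xi_p}^{\xi''}w_\xi(\cdot,\eta'')\le\int_{\xi_p}^{\xi''}w_\xi(\cdot,\eta_p)\le o(1).
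$$
This is the second condition in (3.7), with $\Gamma'=\bar D/2$. Apply Lemmas 3.3 and 3.4. ∎

### 3.3. Folding and the Limit Problem

Write $W_k=2k+1$. This number will correspond to the wall $u=(-1)^k$. For $\alpha\in C[-L',0]$, let $\phi(\xi,\eta)$ be the mean of $\alpha$ over $[\eta,\xi]$, and put
$$
\psi(\xi,\eta)=\min_{\eta\le\eta'\le\xi}\phi(\xi,\eta').
$$
The *count* at $(\xi,\eta)$ is the integer $k$ with $W_{k-1}\le\psi<W_k$. With this $k$, define
$$
A[\alpha](\xi,\eta)=(-1)^k(\alpha(\xi)-2k),\qquad U[\alpha](\xi,\eta)=\int_\eta^\xi A[\alpha](\xi',\eta)\,d\xi' .
$$

Now fix $\eta$. For an integer $k$, let $A^k[\alpha]$ be given by the same formula, with the count replaced by its minimum with $k$. Put
$$
H_k(\xi)=\int_\eta^\xi(\alpha-W_k),\qquad y_k(\xi)=\int_\eta^\xi\big((-1)^kA^k[\alpha]-1\big).
$$
Let $M_k$ be the running maximum of $H_k$, and let $R_k=\{H_k=M_k\}$. A point $\xi>\eta$ lies in $R_k$ exactly when $\psi(\xi,\eta)\ge W_k$.

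**Lemma 3.6.**

1. *$y_{k+1}=2M_k-y_k-2s$, and $M_k$ is also the running maximum of $y_k$.*
2. *If $\xi\notin R_k$ and $M_{k-1}(\xi)>0$, then $y_k(\xi)<M_k(\xi)$.*
3. *$U[\alpha]$ is continuous in $(\xi,\eta)$ and in $\alpha$, and $|U[\alpha]|\le s$. For $s>0$, equality holds exactly when $\phi=\psi=W_k$ for some $k$. In that case $U[\alpha]=(-1)^ks$.*

*Proof.* The recursion follows from $A^{k+1}=A^k-2(-1)^kM_k'$. For $k$ very negative, $y_k=H_k=M_k$. Induction then gives $y_k=H_k$ on $R_{k-1}$.

We next prove $y_k\le M_k$ by induction. Let $\xi\notin R_{k-1}$, and let $\xi_1$ be the last point of $R_{k-1}$ before $\xi$. Then
$$
y_k(\xi)=(2M_{k-1}-2M_{k-2}+y_{k-2})(\xi)\le2H_{k-1}(\xi_1)-M_{k-2}(\xi)\le H_k(\xi_1)\le M_k(\xi).
$$
Since $y_k=M_k$ on $R_k$, this proves (1). If $M_{k-1}(\xi)>0$, then $\xi_1>\eta$ and $\alpha(\xi_1)\ge W_{k-1}$. So $M_{k-2}(\xi)>H_{k-2}(\xi_1)$, and the inequality is strict. This proves (2), the case $\xi\in R_{k-1}\setminus R_k$ being immediate.

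Continuity follows from the recursion. Let $k$ be the least integer with $M_k(\xi)=0$. Then $A[\alpha]=A^k[\alpha]$ almost everywhere on $[\eta,\xi]$, so
$$
-2s<M_{k-1}(\xi)-2s\le y_k(\xi)=(-1)^kU[\alpha]-s\le0 .
$$
By (2), equality holds on the right exactly when $\xi\in R_k$. This means $\phi=\psi=W_k$. ∎

**Proposition 3.7.** *If $A(\cdot,-L')\rightharpoonup A[\alpha](\cdot,-L')$ for a continuous $\alpha$, then $U\to U[\alpha]$ uniformly on $\mathcal T_{L'}$.*

*Proof.* Call a continuous function $U$ *elastic* if $|U|\le s$, if $A=U_\xi\in L^2$ at each time, and if both $U$ and $-U$ have the following property: on each rectangle in $\{s>0\}$ on which the function exceeds $-s$, one has $D\in\{0,2v_+\}$ almost everywhere. By (3.3) and Lemma 3.3, every limit point of our sequence is elastic.

The function $U[\alpha]$ is also elastic. Indeed, $\psi$ is continuous and nondecreasing in $\eta$. The count changes from $k$ to $k+1$ when $\psi$ first reaches $W_k$. At that time $\phi=\psi$, so $U[\alpha]=(-1)^ks$, and the quantity $(-1)^kA-1=\alpha-W_k\ge0$ changes sign.

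It remains to show that an elastic function is determined by its initial values.

*Away from the axis.* On a rectangle where $U>-s$, write
$$
w=U-s=f(\xi)+g(\eta)-2\Gamma(\xi,\eta),
$$
where $f$ and $\Gamma$ vanish on the left edge and $\Gamma$ vanishes initially. The function $\Gamma_\xi$ is nonnegative and nondecreasing in $\eta$, and it does not change where $|U|<s$. So a point $\xi$ in its support has $w(\xi,\eta^*)=0$ at some time $\eta^*\le\eta$. Since $w(\cdot,\eta^*)\le0$, (3.7) holds.

Lemma 3.4 now gives $\Gamma=(M(\xi)-c(\eta))_+$. Put $\bar g(\eta)=\max_{\eta'\le\eta}g(\eta')$. Where $M+\bar g<0$ there has been no contact, so $\Gamma=0$. Where $M+\bar g>0$, the inequality $w\le0$ forces $\Gamma>0$. Hence $\Gamma=(M+\bar g)_+$ is determined by the two incoming edges.

*Near the axis.* Suppose $U=U[\alpha]$ up to time $\eta_1<0$. Since $\alpha$ is continuous, after a change of sign we have $A(\cdot,\eta_1)\in(-1,3)$ on some interval $[\eta_1,\xi_2]$. Reflections preserve this range. So $U>-s$ for $\eta_1\le\eta<\xi\le\xi_2$.

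Fix such an $\eta$, and apply the previous formula on rectangles with times in $[\eta_1,\eta]$ whose left edges tend to $\eta$. We get $w(\cdot,\eta)=f-2(M-c)_+$ with $c\ge0$, where now $f(\xi)=\int_\eta^\xi(A(\cdot,\eta_1)-1)$. The inequality $w\le0$ forces $w(\cdot,\eta)=f-2M$.

Thus $U$ is determined for $\xi\le\xi_2$. For a short time after $\eta_1$, finitely many rectangles, each avoiding one of the walls, cover the remaining rays. Proceeding from left to right, we obtain $U=U[\alpha]$ for a short further time. The conclusion follows by continuity. ∎

## 4. Existence of a Self-Reproducing Profile

We prove Proposition 2.1 by choosing $J$, then $b$, and then $n$ large.

### 4.1. An Oscillatory Kernel

Let $(1+\rho\partial)^{-1}$ denote the inverse on bounded functions, and put
$$
Z_J=-(1-\partial)^J(1+\partial)^{-J-1}\,\tfrac12\operatorname{sech}^2(\zeta/2),\qquad\lambda=\sqrt{J/\pi}.
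$$

**Lemma 4.1.** *For large $J$ there are $C_J>0$ and $t_J\in[-4\pi,-2\pi)$ such that $g_J(t)=C_JZ_J((t+t_J)/\lambda)$ converges to*
$$
g_\infty(t)=e^t(\cos t-\sin t)
$$
*with all derivatives, locally uniformly on $t\le2\pi$. On this half-line,*
$$
|g_J^{(k)}(t)|\le C_k\big(e^{t/2}+e^{-c\lambda}e^{t/\lambda}\big). \tag{4.1}
$$

*Proof.* By Fourier inversion,
$$
Z_J(\zeta)=i\int_{i\mathbb R}\frac{\varsigma}{(1+\varsigma)\sin\pi\varsigma}\Big(\frac{1-\varsigma}{1+\varsigma}\Big)^Je^{\varsigma\zeta}\,d\varsigma .
$$
The singularity at $\varsigma=1$ is removable. For $\zeta\le0$, move the contour to the two conjugate rays $\varsigma=1+(1\pm i)y$, $y\ge0$. On the upper ray, the factor multiplying $e^{\varsigma\zeta}$ is bounded by
$$
C\exp\Big(-\frac J{1+y}-\pi y\Big).
$$
For $y=\lambda w$ with $w$ near $1$, it equals a nonzero constant times
$$
\exp\big(-(1-i)\pi\lambda(w+w^{-1})-i\pi w^{-2}\big)\big(1+O(\lambda^{-1})\big).
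$$
The phase is stationary at $w=1$, where the modulus is largest. By Laplace's method, the integral of this factor is comparable to the integral of its modulus. Therefore
$$
Z_J(t/\lambda)=\operatorname{Re}\Big(c_J\int_0^\infty e^{t/\lambda+(1+i)wt}\,d\nu_J(w)\Big),\qquad c_J\ne0 .
$$
Here the complex measures $\nu_J$ have mass $1$ and bounded total variation. Their absolute moments outside any fixed neighborhood of $w=1$ are $O(e^{-c\lambda})$. Choose $C_J$ and $t_J$ so that $C_Jc_Je^{(1+i)t_J}=1+i$. ∎

### 4.2. The Limiting Equations

Put
$$
\hat z(\zeta)=\Delta_1Z_J(\zeta+\theta)-\Delta_2e^\zeta,\qquad H(\eta)=\int_\eta^0(\hat a+\hat z),\qquad\varphi(\eta)=\frac{H(\eta)}{|\eta|}. \tag{4.2}
$$
Consider the following six equations for $(\hat a,\theta,\Delta_1,\Delta_2,\eta_\flat,\eta_{-1})$:
$$
\hat z(0)=2,\qquad H=H'=H''=0\ \text{ at }\eta_{-1},\qquad\varphi(\eta_\flat)=-2,\qquad\varphi'(\eta_\flat)=0. \tag{4.3}
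$$

**Lemma 4.2.** *For large $J$, (4.3) has a solution with invertible Jacobian and with*
$$
\theta<0,\qquad\Delta_1,\Delta_2>0,\qquad\eta_\flat<\eta_{-1}<0,\qquad240<\hat a<242 .
$$
*On $(-\infty,0]$, $\varphi'$ vanishes only at $\eta_\flat$ and $\eta_{-1}$. Moreover $\varphi''(\eta_\flat)>0$ and $\varphi'''(\eta_{-1})>0$.*

*Proof.* Write $\theta=(\vartheta+t_J)/\lambda$ and $\eta_{-1}=(t_*-\vartheta)/\lambda$, and
$$
\hat z(\zeta)=Cg(\vartheta+\lambda\zeta),\qquad g(t)=g_J(t)-qe^{t/\lambda}.
$$
Let $\bar g(t)$ be the mean of $g$ over $[t,\vartheta]$. Three of the equations say that $C=2/g(\vartheta)$, that $\hat a=-Cg(t_*)$, and that $t_\flat=\vartheta+\lambda\eta_\flat$ is a critical point of $\bar g$. The other three are
$$
g'(t_*)=0,\qquad\bar g(t_*)=g(t_*),\qquad\bar g(t_\flat)=g(t_*)-g(\vartheta). \tag{4.4}
$$

Note that $g_\infty=(e^t\cos t)'$ and $g_\infty'=-2e^t\sin t$. Since $e^{3\pi/2}=111.31\ldots$, the equation $e^\vartheta\cos\vartheta=1+\vartheta$ has a root
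$$
\vartheta_\infty\in\big(\tfrac{3\pi}2+0.049,\ \tfrac{3\pi}2+0.05\big),\qquad\text{and}\qquad122<g_\infty(\vartheta_\infty)<123 .
$$
We work near $(t_*,\vartheta,q)=(0,\vartheta_\infty,g_\infty(\vartheta_\infty)-1)$.

*The critical point $t_\flat$.* Put
$$
G(t)=(\vartheta-t)^2\bar g'(t)=\int_t^\vartheta\big(g(t')-g(t)\big)dt',\qquad\text{so that}\qquad G'=-(\vartheta-t)g' .
$$
By (4.1), the contribution of $g_J$ to $G$ converges uniformly to the bounded function $G_\infty$ formed in the same way from $g_\infty$. The contribution of the exponential is negative, of size comparable to $\min((\vartheta-t)^2/\lambda,\lambda)$. Hence $G(-\lambda^{1/4})\to e^\vartheta\cos\vartheta>0$, while $G(-\infty)<0$.

By (4.1), $g'<0$ for $t\le-\lambda^{1/4}$. So $G$ has exactly one zero $t_\flat$ in that range. This zero is simple, and $|t_\flat|=O(\lambda^{1/2})$. It follows that
$$
\bar g(t_\flat)=g(t_\flat)\to-q,\qquad\partial_q\bar g(t_\flat)\to-1,\qquad\partial_\vartheta\bar g(t_\flat)=\frac{g(\vartheta)-\bar g(t_\flat)}{\vartheta-t_\flat}\to0 .
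$$

*Solving (4.4).* The system therefore converges in $C^1$ to
$$
g_\infty'(t_*)=0,\qquad\bar g_\infty(t_*)=g_\infty(t_*),\qquad-q=g_\infty(t_*)-g_\infty(\vartheta).
$$
Our base point solves this system. The Jacobian there is triangular, and it is invertible because $g_\infty''(0)=-2$ and $g_\infty(\vartheta_\infty)\ne1$. So (4.4) has a nondegenerate solution for large $J$. Along these solutions, $g(\vartheta)\to1$ and
$$
\hat a\to2\big(g_\infty(\vartheta_\infty)-2\big)\in(240,242).
$$
Also $\theta<0$, since $\vartheta<2\pi$.

*The sign of $\varphi'$.* At $\vartheta=\vartheta_\infty$, the function $G_\infty$ increases on $(0,\pi)$ and decreases to $0$ on $(\pi,\vartheta)$. Its interior local minima are
$$
G_\infty(-2\pi j)=1+\vartheta-e^{-2\pi j}(1+\vartheta+2\pi j),\qquad j\ge0 .
$$
These are bounded below by a positive constant for $j\ge1$. By (4.4), $G$ has a double zero at $t_*$, with $G''(t_*)>0$. Finally $\bar g'(\vartheta)=g'(\vartheta)/2>0$. Hence $\bar g'>0$ on $[-\lambda^{1/4},\vartheta]\setminus\{t_*\}$, which proves the remaining assertions. ∎

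### 4.3. Proof of Proposition 2.1

Fix $J$ as in Lemma 4.2. Write $b=\beta^{-3}$, $1/n=\beta\nu$ and $a=W_*+b\hat a$. Then
$$
\epsilon:=\frac b\kappa=\frac{\beta\nu}{2+\beta\nu\hat a},\qquad\frac1\kappa=\beta^3\epsilon .
$$
Introduce unknowns $\theta,\Delta_1,\Delta_2,x_1,\dots,x_{J+1}$ by
$$
\mu_1=\frac{e^\theta}{1+e^\theta},\qquad\rho_0=1-\epsilon\Delta_1,\qquad\mu_2=\frac{\epsilon\Delta_2}2,\qquad\eta_j=\eta_{-1}+\beta x_j .
$$

We have $X_{-1}=-\tanh((\zeta+\theta)/2)$. If $m$ solves (2.3), then $\tilde X=2m-X$ satisfies $\tilde X^2+2\rho\tilde X'=X^2-2\rho X'$. For $\tilde X=2m_0-X_{-1}$, this reads
$$
\tilde X^2+2\rho_0\tilde X'=1-\epsilon\Delta_1\operatorname{sech}^2\frac{\zeta+\theta}2 .
$$
At $\epsilon=0$ we have $m_0=(1+e^{\zeta+\theta})^{-1}$ and $\tilde X=1$. So
$$
\tilde X=1-\epsilon\Delta_1(1+\partial)^{-1}\tfrac12\operatorname{sech}^2\frac{\zeta+\theta}2+O(\epsilon^2).
$$
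The map $X\mapsto2m-X$, with $m$ the full solution, fixes constants. Its linearization at $X=1$ is $(1-\rho\partial)(1+\rho\partial)^{-1}$. Also $2m_{J+1}=\epsilon\Delta_2e^{\zeta/\rho_{J+1}}+O(\epsilon^2)$.

By the explicit formulas following (2.3), all these functions depend smoothly on the parameters in every $C^k_b(-\infty,0]$. Hence $\hat z=z_P/b$ extends smoothly to a neighborhood of $\beta=\nu=0$. At that point it is given by (4.2).

Define $H$ and $\varphi$ from $\hat z$ as in (4.2), and use square brackets for divided differences. For $\beta,\nu>0$, the system $F=0$ is equivalent to
$$
\begin{gathered}
\hat z(0)=2,\qquad H[\eta_0]=H[\eta_0,\eta_0]=H[\eta_{-1},\eta_0,\eta_0]=0,\\
\varphi(\eta_\flat)=2(J+1)\beta^3-2,\qquad\varphi'(\eta_\flat)=0,\\
x_j(x_j-x_0)^2H[\eta_{-1},\eta_0,\eta_0,\eta_j]=2j|\eta_j|\qquad(1\le j\le J+1).
\end{gathered}\tag{4.5}
$$
Here $x_0=(\eta_0-\eta_{-1})/\beta$ is smooth and $O(\nu)$. The two systems differ by multiplication with a smooth invertible matrix, so nondegeneracy passes from one to the other.

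The system (4.5) is smooth at $\beta=\nu=0$. There it consists of (4.3) and the equations
$$
x_j^3H'''(\eta_{-1})=12j|\eta_{-1}|,
$$
where $H'''(\eta_{-1})>0$. The implicit function theorem gives a smooth family of nondegenerate solutions for small $(\beta,\nu)$.

The sequence $b\,\hat a(b^{-1/3},0)$ has increments tending to $\hat a(0,0)\notin2\mathbb Z$. We can therefore fix a large integer $b$ for which $b\,\hat a(b^{-1/3},0)\notin2\mathbb Z$. At $\nu=0$, $\varphi$ still has a strict nondegenerate global minimum at $\eta_\flat$. On $(\eta_\flat,0]$ its derivative is positive, except for a double zero at $\eta_{-1}$.

Now take the integer $n$ large. Since $b\hat a\notin2\mathbb Z$, we can choose the odd integer $W_*$ so that $|a|<1$. We have $\phi=W_*+b\varphi$. Near $\eta_{-1}$, the function $H$ is a positive multiple of $(\eta-\eta_{-1})(\eta-\eta_0)^2$. This gives (1)–(3). Property (4) and the restrictions following (2.4) hold because $b$, and then $n$, are large. ∎

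## 5. Existence of a Fixed Point

Assume $(G_p)$, and fix the objects of Proposition 2.1. Write $W_\flat=2k_\flat+1$.

### 5.1. Model Data and Admissible Errors

We use $F$ as a coordinate near $P_*$. Fix $r_0$ so small that properties (1)–(4) hold on the curve
$$
\mathcal Q_0=\{|F_0|\le r_0,\ F_1=F_2=F_3=0\}.
$$
The *events* are the times $\eta_\flat,\eta_{-1},\dots,\eta_{J+1}$, together with the times at which $\phi$ crosses the remaining odd integers in property (3). Each wall in $[W_\flat,a+2b)$ has one event, except $W_*$, which has two. Let $l$ be the number of events. By Lemma 3.6, for $P\in\mathcal Q_0$ they are exactly the contact times of $U[\alpha_P]$ on the ray $\xi=0$.

We choose constants in the following order, uniformly for $P\in\mathcal Q_0$.

* Put $\Theta_i=100^{l(n-1-i)}$ for $-1\le i\le n-1$. Choose $\varepsilon$ with $10\Theta_{-1}\varepsilon<1-|a|$, and $K>10(\|\alpha_P\|_\infty+bn+1)$.
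* Choose $\sigma$ small. The *windows* are the disjoint intervals of length $\sigma$ centered at the events.
* Choose $L\ge1/\sigma$ so large that $|\alpha_P-a|<\varepsilon/2$ on $(-\infty,-L]$ and $|\alpha_P-a-2b|<\varepsilon/2$ on $[-1/L,0]$. Put $L_i=\Theta_iL$.
* Choose $L'\gg KL_{-1}/(1-|a|)$.
* Choose $r_1\gg r_2\gg\delta>0$ small, and finally take $p$ large.

We also require $L$ to be so large that, for $P\in\mathcal Q_0$:

$(*)$ *In the strip $-1/L\le\xi\le0$, all contact points of $U[\alpha_P]$ with $s>0$ lie in the interiors of the windows. Each ray $\xi\in[-1/L,0)$ has count $k_\flat$ before the first window, and is reflected once in each window other than that of $\eta_{-1}$.*

This is possible by continuity, because $\phi_\xi=(\alpha(\xi)-\phi)/s>0$ at the events.

The parameter will range over the box
$$
\mathcal Q=\{|F_0|\le r_0,\ |F_1|\le r_1,\ |F_2|\le r_2,\ |F_3|_\infty\le r_2\}.
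$$
Put
$$
T=p^{1/(2n)},\qquad\Lambda=(p\kappa/|\eta_{-1}|)^{1/n},\qquad h_i=\Lambda^{-i}.
$$
Note that $\Lambda\sim T^2$ and $\Lambda^{2/(p-1)}\to1$.

From now on, $A^k[\alpha]$ is formed at $\eta=-L'$, and is extended to $\xi<-L'$ by $(-1)^k(\alpha-2k)$. For $\alpha$ near $\alpha_P$, the choice of $L'$ gives $\phi(\cdot,-L')<1$. So $A^0[\alpha]=A[\alpha](\cdot,-L')$. We also have
$$
A^{k+b}[\alpha+2b]=(-1)^bA^k[\alpha]. \tag{5.1}
$$

Define
$$
A_P^\sharp(\xi)=\begin{cases}A^0[\alpha_P](\xi),&\xi<-1/L_0,\\A^{k_\flat}[\alpha_P+2bi](\xi/h_i),&-1/L_0\le\xi\le0,\end{cases}
$$
where $i\le n-1$ is the largest index with $|\xi|\le3Th_i$. The model datum $A_P$ is obtained by averaging $A_P^\sharp$ over $[\xi-p^{-2},\xi]$ with a smooth kernel. By Lemma 3.6, $A_P\in C^\infty[-T,0]$ depends continuously on $P$.

The *gaps* between the layers are
$$
G_{-1}=[-T,-L_{-1}],\quad G_i=[-h_i/L_i,-L_ih_{i+1}]\ \ (0\le i\le n-2),\quad G_{n-1}=[-h_{n-1}/L,-Th_n].
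$$
The model is within $\varepsilon$ of $a$ on $G_{-1}$. For $i\ge0$, it is within $\varepsilon$ of $(-1)^{k_\flat}(a+2b(i+1)-2k_\flat)$ on $G_i$.

**Definition 5.1.** A function $e\in C^\infty[-T,0]$ is *admissible* if:

* **(A1)** $|e|\le\Theta_i\varepsilon$ on $G_i$, for $-1\le i\le n-2$.
* **(A2)** $|e|\le\Theta_iK$ and $\big|\int_\xi^0e\big|\le\Theta_i\delta h_i$ on $[-L'h_i,0]$, for $0\le i\le n-2$.
* **(A3)** $e(0)=0$ and $\|e\|_*:=\sup_{[-Th_{n-1},0]}(|e|+h_{n-1}|e'|)\le\delta/L'$.

Let $u$ be the solution with datum $A_P+e$. In a window with wall $W_k$, we form $v$ and $D$ from $(-1)^ku$. Put $\hat e=\Phi_\Lambda(A_P+e)-A_P$, and define
$$
\begin{aligned}
E_0&=(-1)^{k_\flat}\hat e(0),\\
E_1&=D(0)-2\kappa\mu_1\quad\text{for the window of }\eta_{-1},\\
E_2&=D(0)-2\kappa\mu_2\quad\text{for the window of }\eta_{J+1}.
\end{aligned}
$$
Let $E_3$ be the vector $F_3$ computed with the profile $\alpha_P+(-1)^{k_\flat}e(h_{n-1}\cdot)$. For admissible $e$, we have $E_3=F_3+O(\delta)$.

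### 5.2. The Evolution over One Period

**Lemma 5.2.** *Let $P\in\mathcal Q$ and let $e$ be admissible. There is $c>0$, independent of $p$, such that:*

1. *For $-T\le\eta\le-L'$, we have $|u|\le1-c$, and $A$ and $A_\xi$ change by $O(e^{-cp})$.*
2. *On $\{\xi\ge-1/L,\ s\ge1/(2L_{-1})\}$, we have $|u|\le1-c$ outside the windows, and $(-1)^ku\ge\frac12$ in a window with wall $W_k$.*
3. *In each window other than that of $\eta_{-1}$, $D\ge c$ somewhere in every interval $[-2y,-y]$ with $1/L_{-1}\le y\le1/(2L)$.*
4. *Consider the window of $\eta_{-1}$. If $F_1=r_1$, then $D\ge c$ somewhere in $[-1/L_{-1},-c]$. If $F_1=-r_1$, then $|u(0,\cdot)|\le1-c$ in this window.*

*Proof.* By (A1), (A2) and the choice of $L'$, the means of $A_P+e$ over intervals $[\eta,\xi]$ with $\eta\le-L'$ are at most $(1+|a|)/2$ in modulus. A continuity argument using (2.1) and (3.1) gives (1). Section 3 therefore applies on $\mathcal T_{L'}$.

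Suppose (2) or (3) fails along a sequence with $r_1,r_2,\delta\to0$ and $p\to\infty$. A subsequence of the parameters converges to some $P\in\mathcal Q_0$. By $(*)$ and (A2), the data at $\eta=-L'$ converge weakly to $A^0[\alpha_P]$. Proposition 3.7 then contradicts $(*)$.

For (4), argue in the same way with $r_1$ fixed. The limit parameter has $F_2=F_3=0$. If $F_1>0$, then $\phi>W_*$ on $(\eta_{-1},0]$, so all rays close to $0$ are reflected in the window of $\eta_{-1}$. If $F_1<0$, then $W_*-2<\psi(0,\cdot)<W_*$ throughout this window, so there is no contact at $\xi=0$. ∎

Let $S=\mathcal T_T\cap\{\xi\ge-2T/\Lambda,\ \eta\le-T/\Lambda\}$.

**Lemma 5.3.** *Let $P\in\mathcal Q$, let $e$ be admissible, and suppose $E_3=0$.*

1. *If $F_1=\pm r_1$, then $\pm E_1>0$.*
2. *If $E_1=0$ and $F_2=\pm r_2$, then $\pm E_2>0$.*
3. *If $E_1=E_2=0$, then $|u|\le2$ on $S$ and $|E_0-F_0|\le C\sigma$, with $C$ independent of $\sigma$.*
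4. *If $E_0=E_1=E_2=0$, then $\hat e$ satisfies (A1) and (A2) with the right sides divided by $3$.*

*Proof.* It suffices to argue along an arbitrary sequence $p\to\infty$. We pass to subsequences freely and omit errors that tend to zero. By Lemma 5.2(2), nothing changes in the strip between the windows.

**Step 1. The induction hypothesis.** Let $G_i^j$ be obtained from $G_i$ by dividing its left endpoint by $2^j$ and multiplying its right endpoint by $2^j$. For $1\le i\le n-1$, let $\bar A_i$ be the weak limit of $A(h_i\cdot)$ on $[-L',0]$ at the time under consideration. We call it *layer $i$*. It lies between the gaps $G_{i-1}$ and $G_i$.

Suppose $j$ windows have passed and the next wall is $W_k$. After the last window, take $k=b$. Put $k_0=k$, and $k_i=\min(k,k_\flat+b)$ for $i\ge1$. We claim that
$$
\begin{aligned}
\big|A-(-1)^{k_i}(a+2b(i+1)-2k_i)\big|&\le2\cdot4^j\Theta_i\varepsilon&&\text{on }G_i^j,\ i\ge0,\\
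|A|&\le2\cdot10^j\Theta_iK&&\text{on }[-L'h_i,0],\ i\ge1,\\
\Big|\int_{-L'}^\xi\big(\bar A_i-A^{k_{i-1}}[\alpha_P+2bi]\big)\Big|&\le2\cdot3^j\Theta_i\delta&&\text{on }[-L',0],\ i\ge1.
\end{aligned}\tag{5.2}
$$
Here $E_1=0$ is assumed once $\eta_{-1}$ has passed, and $E_2=0$ once $\eta_{J+1}$ has passed. For $j=0$, the claim follows from admissibility. The second line passes through any window by (3.5), applied from a point of the gap on the left.

**Step 2. Transmission from left to right.** Consider a window with wall $W_k$.

*Across a gap.* Suppose $k_i=k$. On $G_i^j$, the function $v$ is within $\epsilon'=2\cdot4^j\Theta_i\varepsilon$ of the constant
$$
v_i=a+2b(i+1)-W_k\ge1-|a| .
$$
Suppose $D$ is bounded below by a positive constant at some point of $G_i^j$. Comparison in (3.4) then gives $|D-2v_i|\le2\epsilon'+C\sigma$ on the rest of $G_i^j$, starting at distance $(\log p)/p$ to the right of that point. There the count increases by one, and the error is at most $4\epsilon'$.

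*Across a layer.* In layer $i$, Lemma 3.5 gives $\bar D=2M'\mathbf 1_{\{\xi>\gamma\}}$. If $D$ is bounded below at some point of $G_{i-1}^{j+1}$, the previous paragraph shows that $\bar D\ne0$.

If the reflection starts to the left of $G_{i-1}^{j+1}$, then $\gamma=-L'$. The primitive $f$ of $\bar v$ is then replaced, for the next wall, by $2M-f-2(\xi+L')$. This map is $3$-Lipschitz in the uniform norm. By Lemma 3.6(1), it sends
$$
A^k[\alpha]\longmapsto A^{k+1}[\alpha]\qquad\text{for every continuous }\alpha. \tag{5.3}
$$

*Into the next gap.* Suppose $W_k<W_\flat+2bi$. For the profile $\alpha_P+2bi$, the set $R_k$ contains $[-1/L,0]$, and $M_k$ is strictly increasing there. Since $\delta$ is small, $M$ is not constant on the left component of $G_i^j\setminus G_i^{j+1}$, rescaled by $h_i$. So $\bar D\ne0$ in layer $i$ implies that $D$ is bounded below at some point of $G_i^j$ with $|\xi|\sim h_i$. If $\gamma=-L'$, that point can be taken to the left of $G_i^{j+1}$.

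**Step 3. The smallest scale.** Put $\zeta=\xi/h_n$ and $m=D/(2\kappa)$. Let $\rho$ be the event time divided by $\eta_{-1}$. Since $h_n=|\eta_{-1}|/(p\kappa)$, (3.4) becomes
$$
\rho m'=m(v/\kappa-m)+O(\sigma|m|)+O(e^{-\sigma p}). \tag{5.4}
$$
We use this on $-RT\le\zeta\le0$, for every fixed $R$. Before the first window, $v$ is asymptotically constant there in $C^1$, by (A3).

Suppose $v/\kappa=X+O(\sigma)$ with $\inf X>0$. There are two cases.

* If the reflection arrives from $G_{n-1}$, then $1/m$ satisfies $\rho(1/m)'=1-(X+O(\sigma))/m$, which is stable towards the right. So $m$ is within $O(\sigma)$ of the full solution of (2.3).
* If instead $m(0)=\mu\in(0,\inf X)$, we solve towards the left. Both $m$ and the partial solution decay exponentially, up to a negligible error, and they differ by $O(\sigma)$.

In both cases (5.4) gives the same bound for the derivative.

**Step 4. The four kinds of windows.**

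*(a) Walls $W_k<W_\flat+2b$, excluding the window of $\eta_{-1}$.* By Lemma 5.2(3), the reflection starts to the left of $G_0^{j+1}$. By Step 2 it crosses every gap and every layer, and it is full at the smallest scale. Thus (5.2) propagates. Just before the window of $\eta_{-1}$, we have $v=\kappa+O(\sigma)$ at the smallest scale.

*(b) The window of $\eta_{-1}$.* Suppose $D$ fails to tend to zero uniformly on some $G_i^{j+1}$, or weakly in some layer. By Steps 2 and 3, $D(0)>\kappa$, and so $E_1>0$. If there is no contact at $\xi=0$, then $D(0)\to0$ and $E_1<0$. Together with Lemma 5.2(4), this proves (1).

If $E_1=0$, it follows that the gaps and layers are unchanged. At the smallest scale, $v/\kappa$ becomes $X_{-1}+O(\sigma)$. The next $J+1$ windows are of kind (a), and they produce $X_0,\dots,X_J$ up to $O(\sigma)$.

*(c) The window of $\eta_{J+1}$, with wall $W_\flat+2b$.* The reflection crosses $G_0$ and layer $1$ as in (a).

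If $F_2=r_2$, then $\min\phi\ge W_\flat+r_2/2$. The model running maximum in layer $1$ is then strictly increasing near $0$. Since $\delta\ll r_2$, the reflection enters $G_1$. By Step 2 it reaches $\xi=0$, so $D(0)>\kappa$ and $E_2>0$. If $F_2=-r_2$, then $f(0)<M(0)$ in layer $1$. So $D(0)\to0$ by Lemma 3.5, and $E_2<0$. This proves (2).

If $E_2=0$, then, as in (b), $D$ tends to zero on $G_i^{j+1}$ for $i\ge1$, and weakly in the layers $i\ge2$. In particular $\bar A_1$ is unchanged on $[-1/L_0,0]$. At the smallest scale, $m=m_{J+1}+O(\sigma)$.

*(d) Walls $W_k>W_\flat+2b$.* Again the reflection crosses $G_0$ and layer $1$. By Lemma 3.6(2) and the smallness of $\delta$, we have $f<M$ on $[-1/L,0]$ in layer $1$. By Lemma 3.5, $A$ and $A_\xi$ change negligibly on $[-h_1/L,0]$.

This proves (5.2). It also shows that, after the last window,
$$
(-1)^{k_\flat+b}A(h_n\zeta)=a+2b(n-1)-2k_\flat+z_P(\zeta)+O(\sigma)\quad\text{in }C^1[-RT,0]. \tag{5.5}
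$$

**Step 5. The end of the period.** After the last window, $A$ is within $\Theta_{-1}\varepsilon/4$ of $(-1)^ba$ on $G_0^l$. By Lemma 3.2, it changes only by $o(1)$ at all later times on the part of $G_0^l$ where $\xi\ge-1/L_{-1}$. By Lemma 5.2(2), the rays further to the right are unchanged up to time $-1/L_{-1}$.

For $-1/L_{-1}\le\eta\le-Th_1$, those rays occupy a fraction $O(1/T)$ of $[\eta,0]$, and $A$ is bounded on them. So the continuity argument of Lemma 5.2(1) applies again. It shows that $A$ and $A_\xi$ change negligibly up to time $-T/\Lambda=-Th_1$. In particular $|u|\le2$ on $S$. Evaluating (5.5) at $\zeta=0$ completes the proof of (3).

The rescaling in (2.2) moves each gap and layer from index $i$ to index $i-1$. By (5.1), the expressions in (5.2) become those of the model. For layer $1$ we use (5.2) after the last window on $[-L',-1/L_0]$, and (5.2) just before the window of $\eta_{J+1}$ on $[-1/L_0,0]$.

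If $E_0=0$, then $F_0=O(\sigma)$, and (5.5) gives $\hat e=O(\sigma)$ on $[-RTh_{n-1},0]$. Since $\Theta_{i-1}=100^l\Theta_i$, assertion (4) follows. ∎

### 5.3. Proof of Proposition 2.2

**Step 1. A truncated map.** Let $\chi$ be a smooth cutoff, $0\le\chi\le1$, equal to $1$ on $[-Th_{n-1},0]$ and supported in $[-2Th_{n-1},0]$. For any $P\in\mathcal Q$ and $e\in C^\infty[-T,0]$, put
$$
\tilde e=(1-\chi)\hat e+\lambda_1\chi\big(\hat e-\hat e(0)\big),\qquad\lambda_1=\min\Big(1,\frac{\delta/L'}{\|\hat e-\hat e(0)\|_*}\Big).
$$
Let $\mathcal N$ be the largest of $\frac14\sup_S|u|$ and the ratios of the left to the right sides in (A1) and (A2) for $\tilde e$. Put $\lambda_2=\min(1,(2-2\mathcal N)_+)$. Then $\lambda_2\tilde e$ is always admissible.

Let $\pi_{\mathcal Q}$ be the coordinatewise projection onto $\mathcal Q$, and let $E=(E_0,E_1,E_2,E_3)$. Consider the continuous map
$$
(F,e)\longmapsto\big(\pi_{\mathcal Q}(F-E),\ \lambda_2\tilde e\big). \tag{5.6}
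$$
If $\lambda_2\ne0$, then $|u|\le4$ on $S$. So, for fixed $p$, the function $\lambda_2\tilde e$ is uniformly bounded, and Lemma A.2 gives
$$
\|(\lambda_2\tilde e)^{(k)}\|_\infty\le\tfrac12\|e^{(k)}\|_\infty+\Psi_k\big(\|e\|_{C^{k-1}}\big),\qquad k\ge1,
$$
with increasing functions $\Psi_k$. We can thus choose $K_0,K_1,\dots$ successively so that (5.6) preserves
$$
\mathcal Q\times\{e:\|e^{(k)}\|_\infty\le K_k\text{ for all }k\}.
$$
This is a compact convex subset of a Fréchet space. By the Schauder–Tychonoff theorem, (5.6) has a fixed point.

At the fixed point, $e$ is admissible. A component of $E$ can be nonzero only if the corresponding coordinate of $F$ is on the boundary of $\mathcal Q$ and has the opposite sign. Since $E_3=F_3+O(\delta)$, we get $E_3=0$. Lemma 5.3 then gives, in turn, $E_1=0$, $E_2=0$ and $E_0=0$.

Now $|\tilde e|\le|\hat e|$, and the two functions agree outside an interval of length $o(h_{n-2})$. Lemma 5.3 therefore gives $\mathcal N\le\frac12$, so $\lambda_2=1$ and $e=\tilde e$.

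**Step 2. Removing the last truncation.** We show that $\|\hat e\|_*\to0$ along any sequence of such fixed points with $p\to\infty$.

By (A3), along a subsequence the parameters converge and
$$
\alpha_P+(-1)^{k_\flat}e(h_{n-1}\cdot)\to\alpha\quad\text{uniformly on }[-L',0].
$$
The limit $\alpha$ is within $O(\delta)$ of the limiting $\alpha_P$ in the Lipschitz norm. By property (4) of Proposition 2.1, layer $n-1$ of the data is exactly $A^{k_\flat}[\alpha+2b(n-1)]$.

Since $e=\hat e$ outside the support of $\chi$, layer $i-1$ of the data is the image of layer $i$ after one period. By (5.1), (5.3) and downward induction, layer $i$ is exactly $A^{k_\flat}[\alpha+2bi]$ for $i\ge1$. At scale one, the data converge weakly to $A^0[\alpha]$. Hence $U\to U[\alpha]$ by Proposition 3.7.

Let $\phi$ now be formed from $\alpha$. It satisfies the equations $F_3=0$, because $E_3=0$. It also satisfies $\phi(\eta_0)=W_*$. Otherwise, the argument for Lemma 5.2(4) and Step 4(b) of Lemma 5.3 would give $E_1\ne0$.

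Since $\delta$ is small, $\phi$ is strictly convex near $\eta_\flat$ and $\eta_0$, and strictly increasing near the other events. By Lemma 3.6(3), each window therefore contains at most one contact time of $U[\alpha]$ on the ray $\xi=0$. In the windows of $\eta_{-1},\dots,\eta_{J+1}$, this time is exactly the center.

It follows that, at the smallest scale, each window can be replaced by an arbitrarily short one, at the cost of an exponentially small error. So (5.4) and (5.5) hold with $o(1)$ in place of $\sigma$. Since $E_0=0$, (5.5) gives first $F_0\to0$, and then $\|\hat e\|_*\to0$.

Thus $\lambda_1=1$ for large $p$, and $e=\hat e$. The function $A_0=A_P+e$ satisfies $\Phi_\Lambda(A_0)=A_0$. It is nonzero, since $|A_0(0)|=a+2bn-2k_\flat+o(1)>1$. ∎

## Appendix A. Miscellaneous Lemmas

In this appendix $p$ is fixed.

**Lemma A.1.** *Assume $(G_p)$. For each $A_0\in C^\infty[-T,0]$, (2.1) has a unique smooth solution on $\mathcal T_T$ with $A(\cdot,-T)=A_0$. It depends continuously on $A_0$ in the $C^\infty$ topology.*

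*Proof.* Extend $A_0$ smoothly to $[-T,1]$, and write
$$
u(\xi,\eta)=\int_0^1A(\eta+ys,\eta)\,dy. \tag{A.1}
$$
Picard iteration in $\eta$ and Gronwall's inequality give uniqueness, smoothness and continuous dependence. They give existence for as long as $A$ stays bounded, and hence for as long as $u$ stays bounded.

The function $ru$ vanishes at $r=0$ and solves $(\partial_t^2-\partial_r^2)(ru)=-ru^p$. By induction, all its even $r$-derivatives vanish at $r=0$. So $u$ is a smooth radial solution of (1.1).

Suppose the maximal time is $\eta_*\le0$. The first identity in (3.2) bounds $A$ in $L^2_\xi$, so $|u|\le Cs^{-1/2}$. It therefore suffices to bound $u$ near the point $t=\eta_*$, $r=0$.

For small $\epsilon$, the ball $\{t=\eta_*-\epsilon,\ r\le2\epsilon\}$ lies in the region of existence. Extend the Cauchy data on this ball to radial $C_c^\infty$ data. By $(G_p)$ and finite speed of propagation, $u$ is bounded near the point in question. This contradicts maximality. ∎

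**Lemma A.2.** *Let $\Lambda\ge2$ range over a compact set, and suppose $|u|\le4$ on $S$. Then, on $[-T/\Lambda,0]$,*
$$
\big|\partial_\xi^k\big(A(\cdot,-T/\Lambda)-A_0\big)\big|\le\Psi_k\big(\|A_0\|_{C^{k-1}}\big),
$$
*where $\Psi_k$ is increasing and $\Psi_0$ is a constant.*

*Proof.* Let $S_k=S\cap\{\xi\ge-(1+2^{-k})T/\Lambda\}$. We bound $\partial_\xi^kN$ on $S_k$ by induction. The lemma then follows by integration in $\eta$. The case $k=0$ is the hypothesis.

Suppose $\partial_\xi^jA$ is bounded on $S_{k-1}$ for $j\le k-1$. Then $\partial_\xi^ju$ is bounded on $S_k$ for $j\le k-1$. This follows from (A.1) where $s\le2^{-k}T/\Lambda$, and from $su_\xi=A-u$ elsewhere. By (3.1), $\partial_\xi^kN$ is a polynomial in these derivatives. ∎

## References

[1] A. Bamberger and M. Schatzman. New results on the vibrating string with a continuous obstacle. *SIAM J. Math. Anal.* 14 (1983).

[2] P. Biane, P. Bougerol and N. O'Connell. Littelmann paths and Brownian paths. *Duke Math. J.* 130 (2005).

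[3] P. Bougerol and M. Defosseux. Pitman transforms and Brownian motion in the interval viewed as an affine alcove. arXiv:1808.09182.

[4] J. Bourgain. Problems in Hamiltonian PDE's. *Geom. Funct. Anal.*, Special Volume, Part I (2000).

[5] K. Buck, A. Carballeira, J. Gómez-Serrano and J. Shi. Blow-up for energy supercritical defocusing nonlinear Schrödinger equations in dimensions three, four and five. arXiv:2609.23685.

[6] T. Buckmaster and J. Chen. Blowup for the defocusing septic complex-valued nonlinear wave equation in $\mathbb R^{4+1}$. Preprint (2024).

[7] M. Cadiot, A. D. Ionescu and S. Palasek. Finite-time blow-up for the real-valued defocusing energy-supercritical NLW. arXiv:2610.06678.

[8] X. Chen, S. Shen and Z. Zhang. The unconditional uniqueness for the energy-supercritical NLS. *Ann. PDE* 8 (2022).

[9] M. Grillakis. Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity. *Ann. of Math.* 132 (1990).

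[10] K. Jörgens. Das Anfangswertproblem im Grossen für eine Klasse nichtlinearer Wellengleichungen. *Math. Z.* 77 (1961).

[11] C. E. Kenig and F. Merle. Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications. *Amer. J. Math.* 133 (2011).

[12] R. Killip and M. Visan. The defocusing energy-supercritical nonlinear wave equation in three space dimensions. *Trans. Amer. Math. Soc.* 363 (2011).

[13] F. Merle, P. Raphaël, I. Rodnianski and J. Szeftel. On blow up for the energy super critical defocusing nonlinear Schrödinger equations. *Invent. Math.* 227 (2022).

[14] OpenAI. Stable self-similar blowup for a supercritical defocusing Schrödinger equation on the torus. Preprint (2026), github.com/openai/math.

[15] J. W. Pitman. One-dimensional Brownian motion and the three-dimensional Bessel process. *Adv. Appl. Probab.* 7 (1975).

[16] M. Schatzman. A hyperbolic problem of second order with unilateral constraints: the vibrating string with a concave obstacle. *J. Math. Anal. Appl.* 73 (1980).

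[17] F. Shao, D. Wei and Z. Zhang. On blow-up for the supercritical defocusing nonlinear wave equation. arXiv:2405.19674.

[18] F. Shao, D. Wei and Z. Zhang. On blow-up for the supercritical defocusing nonlinear scalar wave equation. arXiv:2610.19757.

[19] M. Struwe. Globally regular solutions to the $u^5$ Klein–Gordon equation. *Ann. Scuola Norm. Sup. Pisa Cl. Sci.* 15 (1988).

[20] T. Tao. The high exponent limit $p\to\infty$ for the one-dimensional nonlinear wave equation. *Anal. PDE* 2 (2009).

[21] T. Tao. Finite-time blowup for a supercritical defocusing nonlinear wave system. *Anal. PDE* 9 (2016).
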